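\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
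\newcommand{\cS}{\mathcal S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bg}{\mathbf g}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\one}{\mathbf 1}

\title{The nabla operator, Catalanimals and $\GL_2$-positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
F.~Bergeron predicted that the Schur coefficients of $\nabla^m s_\lambda$ are, up to a sign depending only on $\lambda$, characters of $\GL_2$ in the variables $q$ and $t$. Bergeron and Mazin made a parallel conjecture for lattice paths under a line. We prove both statements, and we prove the first one for every slope in the Schiffmann algebra. They follow from a vanishing theorem. The relevant Catalanimals are Euler characteristics of $\GL_2$-equivariant Koszul complexes, and we show that these complexes have cohomology only in degree zero. The main step lifts the Cauchy identity for semi-symmetric Hall--Littlewood polynomials to a filtration of a complex.
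\end{abstract}

\maketitle

\section{Introduction}

Bergeron, Garsia, Haiman, and Tesler~\cite{BGHT} conjectured that the nabla operator of~\cite{BG} sends every Schur function to a Schur positive function, up to sign. Blasiak, Haiman, Morse, Pun, and Seelinger~\cite{dens} proved this by establishing the formula of Loehr and Warrington~\cite{LW} for $\nabla^ms_\lambda$. Their result covers the functions $s_\lambda[-MX^{m,n}]\cdot1$ of the Schiffmann algebra, where $m,n$ are coprime and $n=1$ gives $\nabla^ms_\lambda$.

The Schur coefficients of these functions are symmetric in $q$ and $t$. They can therefore be expanded a second time, in the polynomials
\[
s_{(a,b)}(q,t)=(qt)^b\bigl(q^{a-b}+q^{a-b-1}t+\cdots+t^{a-b}\bigr).
\]
We call a polynomial \emph{$\GL_2$-positive} if this expansion has nonnegative integer coefficients. Equivalently, the polynomial is symmetric, and the coefficients of each homogeneous component form a unimodal sequence of nonnegative integers. Formulas in terms of lattice paths and LLT polynomials treat $q$ and $t$ differently and do not display this property. F.~Bergeron predicted it in his work on rectangular Catalan combinatorics and multivariate diagonal harmonics; see~\cite{Ber17,Ber20}. Put $\iota(\lambda)=\sum_i\max(\lambda_i-i,0)$.

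\begin{conjecture}[Bergeron]\label{conjB}
For every partition $\lambda$ and all coprime $m,n\geq1$, each Schur coefficient of $(-1)^{\iota(\lambda)}s_\lambda[-MX^{m,n}]\cdot1$ is $\GL_2$-positive.
\end{conjecture}

A partition $\tau$ is \emph{triangular} if it consists of the boxes below some line. The shuffle theorem for paths under any line~\cite{line} attaches to it symmetric functions $A_{\tau,N}$ of degree $N$, recalled in Section~\ref{secGen}. The coefficient $\langle A_{\tau,N},e_N\rangle$ is the $q,t$-enumerator of the partitions contained in $\tau$, and Bergeron and Mazin~\cite{BM} conjectured that it is $\GL_2$-positive. We state their conjecture for all coefficients.

\begin{conjecture}[Bergeron--Mazin]\label{conjBM}
Each Schur coefficient of $A_{\tau,N}$ is $\GL_2$-positive.
\end{conjecture}

We know of the following earlier cases. For $\lambda=(1^k)$ and $n=1$, Conjecture~\ref{conjB} follows from the work of Haiman~\cite{Hai}. For $\lambda=(1)$, Ma~\cite{Ma} realized the function by a filtered module over a rational Cherednik algebra. For the enumerator of subpartitions, explicit positive expansions were found by Gorsky, Hawkes, Schilling, and Rainbolt~\cite{GHSR} for at most three parts, and by Le Mogne and Pons~\cite{LP} for two parts. The coefficients of hook Schur functions in $A_{\tau,N}$ can be reached through knot homology, by combining Caprau, Gonz\'alez, Hogancamp, and Mazin~\cite{CGHM} with Gorsky, Hogancamp, and Mellit~\cite{GHM}. We prove both conjectures in full, beginning with the case of $\nabla$.

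\begin{theorem}\label{thmNabla}
For all partitions $\lambda,\mu$ of the same size and every $m\geq1$, the polynomial $(-1)^{\iota(\lambda)}\langle\nabla^ms_\lambda,s_\mu\rangle$ is $\GL_2$-positive.
\end{theorem}

Up to a sign and a power of $qt$, each function above is obtained from a series $H_{\bg,\kappa}$ of $\GL_l$-characters, called a Catalanimal. This series is the Euler characteristic of the Koszul complex $\cA_\bg$ of the equation $[\phi,\psi]=0$, where $\phi$ and $\psi$ lie in the nilradical of a parabolic subgroup $P_\bg$. The group $\GL_2$ acts on the pair $(\phi,\psi)$. Our main result is that no cancellation occurs between cohomology groups. Admissible pairs are defined in Section~\ref{subCat}; they correspond to the dens of~\cite{dens}.

\begin{theorem}\label{thmVanish}
Let $(\bg,\kappa)$ be admissible and let $W$ be a finite-dimensional $\GL_l$-module. Then
\[
H^i\bigl(P_\bg,\ \cA_\bg\otimes{\det}^\kappa\otimes W\bigr)=0\qquad\text{for all }i\neq0.
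\]
Consequently, every irreducible character has a $\GL_2$-positive coefficient in $H_{\bg,\kappa}$.
\end{theorem}

For the Borel subgroup, $\cA_\bg$ is the complex behind the flag Hilbert scheme of Gorsky, Negu\c t, and Rasmussen~\cite{GNR}; see also Ginzburg~\cite{Gin}. The lack of vanishing results in that setting was pointed out in~\cite[Section~2.2]{GHSR}.

Our starting point is the recent proof by Gu, Kang, Qiu, and Zhang~\cite{GKQZ} of another conjecture of~\cite{BGHT}. They use a two-term relation between Hall--Littlewood polynomials to reach a Catalanimal. They then pair its consecutive blocks, attach two staircases to each pair, and apply the Cauchy identity of~\cite{dens}, which produces a sum of LLT series. We carry out this scheme with complexes in place of polynomials. The two-term relation becomes a braid functor, the Cauchy identity becomes a filtration (Theorem~\ref{thmCauchy}), and each LLT coefficient becomes an $\Ext$ group concentrated in degree zero (Corollary~\ref{corLLT}). The filtration does not respect $\GL_2$. This does no harm, because we use it only to prove vanishing.

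The complexes that replace Hall--Littlewood polynomials are twisted forms of the exotic sheaves of Bezrukavnikov~\cite{Bez}; see also Mautner and Riche~\cite{MR} and, for parabolic subgroups, Achar, Cooney, and Riche~\cite{ACR}. We prove the properties that we need. Ordering weights after a real shift is an idea familiar from \v Spenko and Van den Bergh~\cite{SV}, and a different nonsymmetric Cauchy identity was categorified by Feigin, Makedonskyi, and Orr~\cite{FMO}.

\begin{theorem}\label{thmGen}
Conjectures~\ref{conjB} and~\ref{conjBM} hold.
\end{theorem}

Section~\ref{secBack} fixes notation. Section~\ref{secHL} constructs the Hall--Littlewood complexes, and Section~\ref{secCauchy} proves the Cauchy filtration. Theorems~\ref{thmVanish} and~\ref{thmNabla} are proved in Section~\ref{secCat}, and Theorem~\ref{thmGen} in Section~\ref{secGen}.

\section{Background}\label{secBack}
We first define the Catalanimals that we need. We then describe the categories in which we work and the braid functors that act on them.

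\subsection{Symmetric functions and Catalanimals}\label{subCat}
Our notation for $\nabla$, $\omega$ and $f[-MX^{m,n}]\cdot1$ is that of~\cite{dens,GKQZ}. In particular, $f[-MX^{m,1}]\cdot1=\nabla^mf$ by~\cite[Proposition~2.3.3]{dens}. Let $\boldsymbol\sigma$ be Weyl symmetrization for $\GL_l$, so that $\boldsymbol\sigma(z^\gamma)=\chi_\gamma$ for dominant $\gamma$. The polynomial part of $\sum c_\gamma\chi_\gamma$ is $\sum_{\gamma_l\geq0}c_\gamma s_\gamma[X]$.

Let $\bg=(g_1,\ldots,g_h)$ be a composition of $l$ with positive parts, and let $\kappa\in\Z^h$. Cut $\{1,\ldots,l\}$ into consecutive blocks of sizes $g_i$, and let $\bar a$ be the number of the block containing $a$. Define
\begin{equation}\label{eqH}
H_{\bg,\kappa}=\boldsymbol\sigma\left(\prod_az_a^{\kappa_{\bar a}}\,
\frac{\prod_{\bar a+1<\bar b}(1-qt\,z_a/z_b)}{\prod_{\bar a<\bar b}(1-q\,z_a/z_b)(1-t\,z_a/z_b)}\right),
\end{equation}
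where the denominators are expanded as geometric series. We set $g_0=g_{h+1}=0$.

\begin{definition}\label{defAdm}
The pair $(\bg,\kappa)$ is \emph{admissible} if there are an irrational number $p$ and real numbers $u_0,\ldots,u_h,v_0,\ldots,v_h$ such that
\begin{enumerate}[(i)]
\item $u_i+g_i=v_i+g_{i+1}$ for $0\leq i\leq h$;
\item $\kappa_i=u_i-v_{i-1}+p$ for $1\leq i\leq h$;
\item $u_i>u_j-1$ for $1\leq i<j\leq h$, and $v_j>v_i-1$ for $0\leq i<j\leq h-1$.
\end{enumerate}
\end{definition}

\subsection{Equivariant complexes}\label{subCx}
We work over $\C$. Let $\br=(r_1,\ldots,r_k)$ be a weak composition of $l$, and write $\C^l=V=V_1\oplus\cdots\oplus V_k$ with $\dim V_i=r_i$. Let $P_\br$ be the stabilizer of the subspaces $V_{>j}=\bigoplus_{i>j}V_i$, and put $V_{\leq j}=V/V_{>j}$. The Levi factor and the nilradical are
\[
L_\br=\prod_i\GL(V_i),\qquad \fn_\br=\bigoplus_{i<j}\Hom(V_i,V_j).
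\]
The Borel subgroup $B=P_{(1^l)}$ is lower triangular, and the weights of $\fn_\br^*$ are positive roots $\epsilon_a-\epsilon_b$, $a<b$. The cohomology of a $P_\br$-module $M$ is computed by the Chevalley--Eilenberg complex:
\begin{equation}\label{eqCE}
R\Gamma(P_\br,M)\cong\bigl(\textstyle\bigwedge^\bullet\fn_\br^*\otimes M\bigr)^{L_\br}.
\end{equation}

Let $\cD_\br$ be the bounded derived category of coherent sheaves on the stack $\fX_\br=[\fn_\br/P_\br]$. Empty blocks have no effect on it. We write $M^\vee$ for the derived dual and $\Ext(M,N)$ for the graded space $H^\bullet(P_\br,M^\vee\otimes N)$. The equation $\Ext(M,N)=\C$ means that this space is one-dimensional and lies in degree $0$.

An \emph{$\br$-weight} is a vector $\alpha=(\alpha^{(1)}\mid\cdots\mid\alpha^{(k)})\in\Z^l$ that is weakly decreasing in each block. It determines the irreducible $L_\br$-module $S_\alpha=\bigotimes_iS_{\alpha^{(i)}}V_i$ and the bundle $\cS_\alpha=\cO\otimes S_\alpha$. For $\kappa\in\Z^k$ we put ${\det}^\kappa=\bigotimes_i(\det V_i)^{\kappa_i}$, and $\alpha+\kappa$ is obtained by adding $\kappa_i$ to each entry of the $i$th block.

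Angle brackets denote the triangulated subcategory generated by a set of objects. We write $M\equiv N$ modulo such a subcategory if $M$ and $N$ are joined by a zigzag of morphisms whose cones lie in it. An \emph{iterated extension} of given objects is built from them by finitely many distinguished triangles, with no shifts unless we say so.

\begin{lemma}\label{lemFilt}
Let $E_a$ and $F_a$ be objects indexed by a finite poset. Suppose that $\Ext(E_a,E_b)=0$ unless $a\succeq b$, that $\Ext(E_a,E_a)=\C$, and that $\Ext(F_a,E_b)=\delta_{ab}\C$. Then every $M\in\langle E_a\rangle_a$ is an iterated extension of the objects $E_a\otimes\Ext(F_a,M)$, each taken once.
\end{lemma}

\begin{proof}
The $E_a$ form an exceptional collection. Hence $M$ has a filtration with one factor $E_a\otimes N_a$ for each $a$, where $N_a$ is a graded vector space~\cite{Bon}. Applying $\Ext(F_a,-)$ identifies $N_a$.
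\end{proof}

For $x,y\in\R^l$, write $y\preceq x$ if $y$ lies in the convex hull of the rearrangements of $x$. This is the dominance preorder. It is unchanged if we add a constant to all entries of both vectors, or append the same entries to both. It implies $\min y\geq\min x$ and $\|y\|\leq\|x\|$.

\subsection{Braid functors}
The category $\cD_{(1^l)}$ is the $\GL_l$-equivariant derived category of $T^*(\GL_l/B)$. Let $P_i\supset B$ be the minimal parabolic subgroup for the root $\epsilon_i-\epsilon_{i+1}$. We use the following part of the affine braid group action.

\begin{theorem}[\cite{Ric,BR}]\label{thmBraid}
For $1\leq i<l$ there is an autoequivalence $T_i$ of $\cD_{(1^l)}$ which commutes with tensoring by any finite-dimensional $P_i$-module and satisfies
\[
T_i\cO\cong\cO,\qquad T_i\cS_{\epsilon_{i+1}}\cong\cS_{\epsilon_i}.
\]
\end{theorem}

The kernel of $T_i$ is the structure sheaf of a closed subscheme of the fiber square of $T^*(\GL_l/B)$ over $\GL_l/P_i$, so the commutation is the projection formula. The last isomorphism lifts the straightening relation $Q_{(\ldots,a,a+1,\ldots)}=tQ_{(\ldots,a+1,a,\ldots)}$ used in~\cite[Section~4.1]{GKQZ}.

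\section{Hall--Littlewood complexes}\label{secHL}
In this section we orthogonalize the bundles $\cS_\alpha$ with respect to an order that depends on real parameters. The resulting complexes play the role of the semi-symmetric Hall--Littlewood polynomials of~\cite{dens}. We treat the Borel subgroup first and deduce the general case from it.

\subsection{Definition and properties}
An \emph{offset} for $\br$ is a vector $\bu\in\R^k$ with $u_i-u_j\notin\Z$ for $i\neq j$. Let $\rho$ be the $\br$-weight with blocks $(r_i-1,\ldots,1,0)$. For an $\br$-weight $\alpha$, let $[\alpha]\in\R^l$ be obtained from $\alpha+\rho$ by adding $u_i$ to each entry of the $i$th block. The entries of $[\alpha]$ are distinct, and the set of entries determines $\alpha$.

Write $\beta\preceq\alpha$ if $[\beta]\preceq[\alpha]$. This is a partial order, and only finitely many elements lie below a given one. Let $m_j(\alpha)$ be the least entry in the first $j$ blocks of $[\alpha]$. Write $\beta\vartriangleleft\alpha$ if $\beta\prec\alpha$ and $m_j(\beta)\geq m_j(\alpha)$ for all $j$. Put $\cD_{\prec\alpha}=\langle\cS_\beta:\beta\prec\alpha\rangle$.

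\begin{definition}\label{defE}
We denote by $\cE_\alpha=\cE^\bu_\alpha$ an object of $\cD_\br$ such that
\[
\cE_\alpha\equiv\cS_\alpha\ \text{ modulo }\cD_{\prec\alpha},
\qquad
\Ext(\cD_{\prec\alpha},\cE_\alpha)=0.
\]
\end{definition}

Such an object is unique up to isomorphism. Indeed, two of them become isomorphic in the Verdier quotient by $\cD_{\prec\alpha}$, and this quotient does not change morphisms into objects right orthogonal to $\cD_{\prec\alpha}$. For $c\in\R$ and $\kappa\in\Z^k$, uniqueness gives
\begin{equation}\label{eqWind}
\cE^\bu_\alpha\otimes{\det}^\kappa\cong\cE_{\alpha+\kappa}^{\bu-\kappa+(c,\ldots,c)}.
\end{equation}
This replaces the winding lemma~\cite[Lemma~6.2.2]{dens}.

\begin{proposition}\label{propE}
The objects $\cE_\alpha$ exist and have the following properties.
\begin{enumerate}[(a)]
\item $\Ext(\cS_\beta,\cE_\alpha)=0$ unless $\beta\succeq\alpha$, and $\Ext(\cS_\alpha,\cE_\alpha)=\C$.
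\item $\cE_\alpha\equiv\cS_\alpha$ modulo $\langle\cS_\beta:\beta\vartriangleleft\alpha\rangle$.
\item $\cE_\alpha\otimes V$ is an iterated extension of the $\cE_{\alpha+\epsilon_a}$ for which $\alpha+\epsilon_a$ is an $\br$-weight.
\end{enumerate}
\end{proposition}

By \eqref{eqWind}, it suffices to prove this for $\bu\in(0,1)^k$.

\subsection{The Borel case}
Let $\br=(1^l)$. We index objects by the vector $x=[\alpha]$, whose entries have distinct fractional parts $\{x_a\}$. Thus $\cO(x)=\cS_{\lfloor x\rfloor}$ and $\cE(x)=\cE^{\{x\}}_{\lfloor x\rfloor}$, and $\cD_{\prec x}$ is generated by the $\cO(y)$ with $y\in x+\Z^l$ and $y\prec x$. Set
\[
T_i^x=\begin{cases}T_i&\text{if }\{x_i\}>\{x_{i+1}\},\\ T_i^{-1}&\text{otherwise.}\end{cases}
\]
This functor depends only on $x+\Z^l$, and its inverse is $T_i^{s_ix}$.

\begin{lemma}\label{lemRank}
We have $T_i^x\cO(x)\equiv\cO(s_ix)$ modulo the subcategory generated by the $\cO(y)$, where $y\in s_ix+\Z^l$ lies on the open segment between $x$ and $s_ix$. If $|x_i-x_{i+1}|<1$, then $T_i^x\cO(x)\cong\cO(s_ix)$.
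\end{lemma}

\begin{proof}
Call $g=x_i-x_{i+1}$ the gap of $x$. If $|g|<1$, then $\lfloor x_i\rfloor-\lfloor x_{i+1}\rfloor$ lies in $\{0,-1\}$ when $T_i^x=T_i$, and in $\{0,1\}$ otherwise. The claim follows from Theorem~\ref{thmBraid} after tensoring by a character of $P_i$.

We proceed by induction on $\lceil|g|\rceil$. Let $U$ be the $P_i$-module with weights $\epsilon_i,\epsilon_{i+1}$. For $g>1$ there is a triangle
\[
\cO(x-\epsilon_i+\epsilon_{i+1})\to\cO(x-\epsilon_i)\otimes U\to\cO(x).
\]
Apply $T_i^x$ and work modulo line bundles whose gap has absolute value less than $g$. By induction, the first term becomes zero and the second becomes $\cO(s_ix-\epsilon_{i+1})\otimes U$. The latter has the two factors $\cO(s_ix)$ and a line bundle of gap $2-g$, so it is congruent to $\cO(s_ix)$. For $g<-1$, argue in the same way with $\cO(x-\epsilon_{i+1})\otimes U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propE} for $\br=(1^l)$]
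Let $x^+$ be the decreasing rearrangement of $x$. Pass from $x^+$ to $x$ by adjacent transpositions, each of which moves a larger entry to the right of a smaller one. Let $w$ be their product. Let $\mathsf T$ be the composite of the functors $T_i^y$, where $y$ is the vector just before the transposition $s_i$. Lemma~\ref{lemRank}, applied also to the inverse functors, shows that for all $y\in x^++\Z^l$,
\[
\mathsf T\cD_{\prec y}=\cD_{\prec wy},\qquad\mathsf T\cO(y)\equiv\cO(wy)\ \text{ modulo }\cD_{\prec wy}.
\]
Hence $\mathsf T\cE(y)\cong\cE(wy)$ whenever $\cE(y)$ exists, and $\mathsf T$ preserves property (a).

By \eqref{eqCE}, the space $\Ext(\cO(y),\cO(x^+))$ is $\C$ for $y=x^+$. It vanishes unless $y-x^+$ is a sum of positive roots, and this condition forces $y\succeq x^+$. Therefore $\cE(x^+)=\cO(x^+)$ and $\cE(x)=\mathsf T\cO(x^+)$ exist and satisfy (a).

We prove (b) one transposition at a time. Let $x=s_ix'$ with $x'_i>x'_{i+1}$. Suppose that $y'=x'$ or $y'\vartriangleleft x'$, and let $y$ lie on the segment between $y'$ and $s_iy'$. For $j\neq i$ we have $m_j(y)\geq m_j(y')\geq m_j(x')=m_j(x)$, and
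\[
m_i(y)\geq m_{i+1}(y')\geq m_{i+1}(x')=m_i(x).
\]
So Lemma~\ref{lemRank} carries (b) from $x'$ to $x$.

The functor $\mathsf T$ commutes with tensoring by $V$, so in (c) we may assume that $x$ is decreasing. Then $\cE(x)\otimes V$ is filtered by the $\cO(x+\epsilon_a)$. Sorting $x+\epsilon_a$ only moves $x_a+1$ past entries in the interval $(x_a,x_a+1)$. The last assertion of Lemma~\ref{lemRank} gives $\cE(x+\epsilon_a)\cong\cO(x+\epsilon_a)$, which proves (c).
\end{proof}

\subsection{The general case}
Define $\Pi\colon\cD_{(1^l)}\to\cD_\br$ by
\[
\Pi M=R\operatorname{Ind}_B^{P_\br}\bigl(M|_{\fn_\br}\otimes\C_{-\rho}\bigr),
\]
where the restriction is derived. For $y\in[0]+\Z^l$ we continue to write $\cO(y)$ for the line bundle of weight $\lfloor y\rfloor$ on $\fX_{(1^l)}$. We need two facts.
\begin{enumerate}[(1)]
\item If $y$ has a repeated entry, then $\Pi\cO(y)=0$. Otherwise $\Pi\cO(y)$ is a shift of $\cS_\beta$, where $[\beta]$ is obtained by sorting each block of $y$. There is no shift if $y=[\beta]$.
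\item We have $\Ext(\cS_\beta,\Pi M)\cong\Ext(N_\beta,M)$, where $N_\beta$ is an iterated extension of one copy of $\cO([\beta])$ and of shifts of line bundles $\cO(y)$ with $y\preceq[\beta]$ and $y\neq[\beta]$.
\end{enumerate}
The first is Bott's theorem. For the second, take $N_\beta=(\cO_{\fn_\br})^\vee\otimes S_\beta\otimes\C_\rho$ and use the Koszul resolution of $\cO_{\fn_\br}$ on $\fn_{(1^l)}$. The weights that occur are those of $S_\beta$, plus $\rho$, minus a sum of distinct positive roots of $L_\br$. These are the weights of $S_\beta\otimes S_\rho$, and the highest one occurs once.

\begin{proof}[Proof of Proposition~\ref{propE}]
Let $x=[\alpha]$, and let $\varepsilon\in\R^l$ be small with distinct entries. Each argument below involves finitely many vectors. We may thus assume that a weak inequality between vectors perturbed by $\varepsilon$ implies the same inequality without the perturbation.

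Sorting $x+\varepsilon$ never exchanges two entries of the same block. Hence the functor $\mathsf T$, and with it $\cE(x+\varepsilon)$, is independent of $\varepsilon$. We show that $\cE_\alpha=\Pi\cE(x+\varepsilon)$ has the required properties. If $y\in x+\Z^l$ is a rearrangement of $x$ different from $x$, then it is a rearrangement within blocks. In that case $\|y+\varepsilon\|>\|x+\varepsilon\|$ when $\varepsilon$ is increasing, and $\|y+\varepsilon\|<\|x+\varepsilon\|$ when $\varepsilon$ is decreasing.

Take $\varepsilon$ increasing. Then no such $y$ satisfies $y+\varepsilon\preceq x+\varepsilon$, so (b) follows from the Borel case and (1).

Take $\varepsilon$ decreasing. If $\Ext(\cS_\beta,\cE_\alpha)\neq0$, then (2) and the Borel case give a vector $y\preceq[\beta]$ with $y+\varepsilon\succeq x+\varepsilon$. Hence $\beta\succeq\alpha$. For $\beta=\alpha$, such a $y$ is a rearrangement of $x$, so it equals $x$ and contributes $\C$. This proves (a), and (a) and (b) give existence.

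By the Borel case and the projection formula, $\cE_\alpha\otimes V$ is an iterated extension of the objects $M_a=\Pi\cE(x+\epsilon_a+\varepsilon)$. If $\alpha+\epsilon_a$ is an $\br$-weight, then $M_a=\cE_{\alpha+\epsilon_a}$. Otherwise $x+\epsilon_a$ has a repeated entry. By (1), $M_a$ is then built from bundles $\cS_\beta$ with $[\beta]\preceq x+\epsilon_a$. Since $[\beta]$ has distinct entries, $[\beta]\not\succeq x+\epsilon_a$, and (2) gives $\Ext(\cS_\beta,M_a)=0$. Thus $\Ext(M_a,M_a)=0$, so $M_a=0$. This proves (c).
\end{proof}

\subsection{Dual objects and LLT coefficients}\label{subDual}
Let a superscript $\mathrm{op}$ denote reversal of the order of the blocks, with the order inside each block unchanged. Passing to the dual flag and the transposed endomorphism is an isomorphism $D\colon\fX_\br\to\fX_{\br^{\mathrm{op}}}$, and $D^*\cS_{\alpha^{\mathrm{op}}}=\cS_\alpha^\vee$. Define
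\begin{equation}\label{eqF}
\cF^\bu_\alpha=\bigl(D^*\cE^{\bu^{\mathrm{op}}}_{\alpha^{\mathrm{op}}}\bigr)^\vee.
\end{equation}
Then $\cF_\alpha\equiv\cS_\alpha$ modulo $\cD_{\prec\alpha}$, and $\Ext(\cF_\alpha,\cS_\beta)=0$ unless $\beta\succeq\alpha$. Together with Proposition~\ref{propE}(a), this gives
\begin{equation}\label{eqOrth}
\Ext(\cF^\bu_\beta,\cE^\bu_\alpha)=\delta_{\alpha\beta}\,\C.
\end{equation}
On any finite lower set of weights, the three families $\cS_\alpha$, $\cE_\alpha$ and $\cF_\alpha$ generate the same subcategory. Lemma~\ref{lemFilt} applies there to the pairs $(\cE_\alpha,\cF_\alpha)$, and also to the pairs $(\cF_\alpha^\vee,\cE_\alpha^\vee)$.

\begin{corollary}\label{corLLT}
For every finite-dimensional $\GL_l$-module $W$, we have
\[
\Ext^i(\cF^\bu_\beta,\cE^\bu_\alpha\otimes W)=0\qquad\text{for }i\neq0.
\]
\end{corollary}

\begin{proof}
An irreducible $W$ is a summand of some $V^{\otimes a}\otimes(\det V)^{-b}$. By Proposition~\ref{propE}(c) and \eqref{eqWind}, the tensor product of this module with $\cE^\bu_\alpha$ is an iterated extension of objects $\cE^\bu_\gamma$. Now apply \eqref{eqOrth}.
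\end{proof}

\section{The Cauchy filtration}\label{secCauchy}
In this section we lift the Cauchy identity~\cite[Theorem~6.1.3]{dens}. We first treat two equal compositions, and then remove variables one at a time.

\subsection{Statement}
Let $\br$ and $\bs$ be weak compositions of length $k$. Write $(V,\phi)$ and $(V',\phi')$ for the flagged space and its endomorphism on the two factors of $\fX_\br\times\fX_\bs$. Put
\[
\fa=\bigoplus_{i\leq j}\Hom(V_i,V'_j),\qquad\fa^+=\bigoplus_{i<j}\Hom(V_i,V'_j).
\]
For $\psi\in\fa$ we have $\phi'\psi-\psi\phi\in\fa^+$. Let
\[
\cK_{\br,\bs}=\C[\fn_\br\times\fn_\bs\times\fa]\otimes\textstyle\bigwedge^\bullet(\fa^+)^*
\]
be the Koszul complex of this section. Its part $\cK^d_{\br,\bs}$ of total degree $d$ in $\fa^*$ and $(\fa^+)^*$ is a bounded complex of vector bundles on $\fX_\br\times\fX_\bs$. A tuple of partitions $\bl=(\lambda^{(1)},\ldots,\lambda^{(k)})$ is regarded as a weight by padding with zeros.

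\begin{theorem}\label{thmCauchy}
Let $\bu$ and $\bv$ be offsets with $u_i+r_i=v_i+s_i$ for all $i$. For $i<j$, suppose that $u_i>u_j-1$ whenever $r_i>0$, and that $v_j>v_i-1$ whenever $s_j>0$. Then $\cK^d_{\br,\bs}$ is an iterated extension of the objects
\[
\cE^\bu_{\bl}\boxtimes(\cF^\bv_{\bl})^\vee,\qquad|\bl|=d,\quad\ell(\lambda^{(i)})\leq\min(r_i,s_i).
\]
\end{theorem}

\subsection{Equal compositions}
Let $\br=\bs$ have positive parts, and write $\cK=\cK_{\br,\br}$. Let $\mathcal P_d\subset\cD_\br$ be generated by the $\cS_{\bl}$, where $\bl$ is a tuple of partitions with $|\bl|=d$.

\begin{lemma}\label{lemDiag}
For $M,N\in\mathcal P_d$, we have
\[
H^\bullet\bigl(\fX_\br\times\fX_\br,(M^\vee\boxtimes N)\otimes\cK^d\bigr)\cong\Ext(M,N).
\]
\end{lemma}

\begin{proof}
We may replace $\cK^d$ by $\cK$, since the center of $\GL(V)$ acts on $\cK^{e}$ with weight $e$. Let $f_i$ be the determinant of the diagonal block $V_i\to V'_i$ of $\psi$. Let $\cK_j$ be obtained from $\cK$ by inverting $f_i$ for all $i>j$, so that $\cK_k=\cK$.

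In $\cK_0$ the map $\psi$ is an isomorphism of flags, and the equation can be solved for $\phi'$. Thus $\cK_0$ resolves the direct image of $\cO$ under the diagonal map of $\fX_\br$, and the lemma holds with $\cK_0$ in place of $\cK$. It remains to show, for each $j$ and each tuple of partitions $\bl$, that
\begin{equation}\label{eqLoc}
R\Gamma(P_\br,S_{\bl}^*\otimes\cK_j)\to R\Gamma(P_\br,S_{\bl}^*\otimes\cK_{j-1})
\end{equation}
is a quasi-isomorphism, where $P_\br$ acts through the first factor.

Suppose first that $j=k$, and use \eqref{eqCE}. Let $Z=\Hom(V_k,V'_k)$. As a $\GL(V_k)$-module, $\C[Z][f_k^{-1}]/\C[Z]$ is a sum of modules $S_\gamma V_k$ in which $\gamma$ has a negative entry. Every other tensor factor is polynomial in $V_k^*$. Hence the cone of \eqref{eqLoc} has no $\GL(V_k)$-invariants, and it vanishes.

For general $j$, let bars denote the maps induced on $V_{\leq j}$ and $V'_{\leq j}$. In both complexes, $\psi$ maps $V_{>j}$ isomorphically onto $V'_{>j}$. So the components of $\phi'\psi-\psi\phi$ with target in $V'_{>j}$ can be solved uniquely for the components of $\phi$ with target in $V_{>j}$. Each complex is therefore quasi-isomorphic to its equivariant subcomplex in the variables $\bar\phi,\phi',\psi$, with the single equation $\bar\phi'\bar\psi=\bar\psi\bar\phi$.

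The map $\psi\mapsto\bar\psi$ is a torsor under the kernel $N_j$ of $P_\br\to P_{(r_1,\ldots,r_j)}$, and $\psi$ identifies $V_i$ with $V'_i$ for $i>j$. After taking $N_j$-cohomology, \eqref{eqLoc} becomes the corresponding map for $(r_1,\ldots,r_j)$, pulled back to the second factor $\fX_\br$ and tensored with $\bigotimes_{i>j}(S_{\lambda^{(i)}}V'_i)^*$. This is the case already treated.
\end{proof}

\begin{lemma}\label{lemEqual}
Theorem~\ref{thmCauchy} holds if $\br=\bs$ has positive parts and all $u_i$ lie in one interval $[c,c+1)$.
\end{lemma}

\begin{proof}
Here $\bu=\bv$. A weight $\alpha$ is a tuple of partitions exactly when $\min[\alpha]\geq c$, so the tuples with $|\bl|=d$ form a finite lower set. The terms of $\cK^d$ are filtered by bundles $\cS_{\bl}\boxtimes\cS_{\bl'}^\vee$ with $\bl,\bl'$ in this set. By the K\"unneth formula, Lemma~\ref{lemFilt} applies to the objects $\cE_{\bl}\boxtimes\cF_{\bl'}^\vee$, with dual family $\cF_{\bl}\boxtimes\cE_{\bl'}^\vee$. By Lemma~\ref{lemDiag} and \eqref{eqOrth}, the multiplicity spaces are
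\[
\Ext(\cF_{\bl}\boxtimes\cE_{\bl'}^\vee,\cK^d)\cong\Ext(\cF_{\bl},\cE_{\bl'})=\delta_{\bl\bl'}\,\C.\qedhere
\]
\end{proof}

\subsection{Removing a variable}
Fix $j$ with $r_j\geq1$, and put $\theta=u_j$. Obtain $\br^-$ from $\br$ by lowering $r_j$ by one, and $\bu^-$ from $\bu$ by raising $u_j$ by one. Adding a line to the $j$th block, with $\phi$ extended by zero, defines a map $\fX_{\br^-}\times B\mathbb G_m\to\fX_\br$. Let $\mathsf R\colon\cD_\br\to\cD_{\br^-}$ be derived pullback followed by taking $\mathbb G_m$-invariants. On a bundle that is a polynomial functor of $V_j$, it replaces $V_j$ by the smaller space. In particular,
\begin{equation}\label{eqRK}
(\mathsf R\boxtimes\mathrm{id})\,\cK^d_{\br,\bs}=\cK^d_{\br^-,\bs}.
\end{equation}

Let $\cC$ be the set of $\br$-weights with $m_j(\alpha)\geq\theta$. For $\alpha\in\cC$, the block $\alpha^{(j)}$ is a partition. Let $\cC_0\subset\cC$ be the subset where this block ends in $0$; equivalently, $m_j(\alpha)=\theta$. For $\alpha\in\cC_0$, let $\alpha^-$ be obtained by deleting that zero. With the offset $\bu^-$, the vector $[\alpha^-]$ is $[\alpha]$ with the entry $\theta$ deleted. Hence $\alpha\mapsto\alpha^-$ preserves and reflects the order. We have $\mathsf R\cS_\alpha=\cS_{\alpha^-}$ for $\alpha\in\cC_0$, and $\mathsf R\cS_\alpha=0$ for $\alpha\in\cC\setminus\cC_0$.

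\begin{lemma}\label{lemRemove}
We have $\mathsf R\cE^\bu_\alpha\cong\cE^{\bu^-}_{\alpha^-}$ for $\alpha\in\cC_0$, and $\mathsf R\cE^\bu_\alpha=0$ for $\alpha\in\cC\setminus\cC_0$.
\end{lemma}

\begin{proof}
The second assertion follows from Proposition~\ref{propE}(b). Let $\alpha\in\cC_0$. The same result shows that $\mathsf R\cE_\alpha\equiv\cS_{\alpha^-}$ modulo $\cD_{\prec\alpha^-}$.

\medskip\noindent\textbf{Case 1: $j=k$.}
For $\beta\in\cC$ and $\gamma\in\cC_0$, we claim that $\mathsf R$ induces an isomorphism
\begin{equation}\label{eqStable}
\Ext(\cS_\beta,\cS_\gamma)\cong\Ext(\mathsf R\cS_\beta,\mathsf R\cS_\gamma).
\end{equation}
In the complex \eqref{eqCE} for the left side, the $\GL(V_k)$-invariants have the form
\[
\Hom_{\GL(V_k)}\bigl(Q(V_k),S_{\gamma^{(k)}}V_k\bigr),
\]
where $Q$ is a polynomial functor. Since $\gamma^{(k)}$ has fewer than $r_k$ nonzero parts, this space is unchanged when $V_k$ is replaced by a hyperplane. That proves the claim.

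Every $\beta\preceq\alpha$ lies in $\cC$. Every $\br^-$-weight below $\alpha^-$ has all entries greater than $\theta$, so it has the form $\gamma^-$ with $\gamma\in\cC_0$. By \eqref{eqStable}, $\mathsf R$ is an equivalence
\[
\langle\cS_\gamma:\gamma\in\cC_0,\ \gamma\preceq\alpha\rangle\longrightarrow\langle\cS_\delta:\delta\preceq\alpha^-\rangle.
\]
Let $N$ be the preimage of $\cE_{\alpha^-}$. Then $N\equiv\cS_\alpha$ modulo $\cD_{\prec\alpha}$. For $\beta\prec\alpha$, \eqref{eqStable} gives $\Ext(\cS_\beta,N)\cong\Ext(\mathsf R\cS_\beta,\cE_{\alpha^-})=0$. Hence $N\cong\cE_\alpha$, as required.

\medskip\noindent\textbf{Case 2: $j$ arbitrary.}
Let $\beta$ be an $\br^-$-weight with $\Ext(\cS_\beta,\mathsf R\cE_\alpha)\neq0$. It suffices to show that $\beta\succeq\alpha^-$. Write $\beta=(\beta'\mid\beta'')$, where $\beta'$ consists of the first $j$ blocks. Let $\pi\colon\fX_\br\to\fX_{(r_1,\ldots,r_j)}$ be the projection, and put
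\[
M=R\pi_*\bigl(\cE_\alpha\otimes\cS_{\beta''}^\vee\bigr).
\]

For $\gamma=(\gamma'\mid\gamma'')\in\cC$, we compute $R\pi_*(\cS_\gamma\otimes\cS^\vee_{\beta''})$ by the Chevalley--Eilenberg complex. The coordinates along the fibers of $\pi$ involve the first $j$ blocks only through $V_{\leq j}\otimes V_{>j}^*$. The result is therefore a bounded complex with terms $\cS_{\gamma'}\otimes Q(V_{\leq j})$, where $Q$ is a polynomial functor of finite degree. These terms are filtered by bundles $\cS_\delta$ with $\delta\geq\gamma'$ entrywise, so $\min[\delta]\geq\theta$. All $\mathbb G_m$-weights are nonnegative, so applying $\mathsf R$ to this complex gives the corresponding complex for $\br^-$.

By Proposition~\ref{propE}(b), $\cE_\alpha$ is built from such bundles $\cS_\gamma$. It follows that $M$ lies in $\langle\cS_\delta:\min[\delta]\geq\theta\rangle$, and that the base change map
\[
\mathsf RM\to R\pi_*\bigl(\mathsf R\cE_\alpha\otimes\cS^\vee_{\beta''}\bigr)
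\]
is an isomorphism. Thus $\Ext(\cS_{\beta'},\mathsf RM)\neq0$.

By Lemma~\ref{lemFilt}, $M$ is built from shifts of objects $\cE_\delta$ with $\min[\delta]\geq\theta$ and $\Ext(\cF_\delta,M)\neq0$. For each such $\delta$ there is $\delta_1\preceq\delta$ with
\[
0\neq\Ext(\cS_{\delta_1},M)=\Ext(\cS_{(\delta_1\mid\beta'')},\cE_\alpha).
\]
Proposition~\ref{propE}(a) then gives $(\delta\mid\beta'')\succeq\alpha$. By Case~1, $\mathsf RM$ is built from shifts of the $\cE_{\delta^-}$, for those $\delta$ with $\min[\delta]=\theta$. So $\beta'\succeq\delta^-$ for one of them, and $\beta\succeq(\delta^-\mid\beta'')\succeq\alpha^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCauchy}]
Choose integers $n_i\geq\max(r_i,s_i,1)$ such that all the numbers $u_i+r_i-n_i$ lie in one interval $[c,c+1)$. Lemma~\ref{lemEqual} gives the filtration for the composition $(n_1,\ldots,n_k)$ on both sides, with these numbers as the offset.

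On the first factor, shrink block $j$ from size $n_j$ to size $r_j$, for $j=1,\ldots,k$ in turn. At each step we have $\theta\leq u_j-1$, and every nonempty earlier block already has its final offset $u_i>u_j-1$. Hence every tuple of partitions lies in $\cC$. By \eqref{eqRK} and Lemma~\ref{lemRemove}, the step discards the terms in which $\lambda^{(j)}$ has become too long and preserves the form of the others.

Now shrink the blocks of the second factor, for $j=k,\ldots,1$. The functor $\mathsf R$ commutes with $D^*$, so by \eqref{eqF} the same lemma applies to the objects $\cF_{\bl}^\vee$ with the blocks reversed. Its hypothesis is the assumed inequality on $\bv$.
\end{proof}

\section{Catalanimals and the vanishing theorem}\label{secCat}
We now restrict the Cauchy filtration to the diagonal and prove Theorem~\ref{thmVanish}. We then check that the Catalanimal of a Schur function is admissible, and we end with an example.

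\subsection{Proof of Theorem~\ref{thmVanish}}
For $\phi,\psi\in\fn_\bg$, the commutator $[\phi,\psi]$ lies in $\mathfrak m=\bigoplus_{i+1<j}\Hom(V_i,V_j)$. Let
\[
\cA_\bg=\Sym(\fn_\bg^*\otimes\C^2)\otimes\textstyle\bigwedge^\bullet\bigl(\mathfrak m^*\otimes\bigwedge^2\C^2\bigr)
\]
be the Koszul complex of the equation $[\phi,\psi]=0$, with $\bigwedge^a$ in degree $-a$. The commutator is alternating, so this is a complex of $P_\bg\times\GL_2$-modules.

\begin{proof}[Proof of Theorem~\ref{thmVanish}]
Take $\br=(g_0,\ldots,g_h)$ and $\bs=(g_1,\ldots,g_{h+1})$, with blocks numbered from $0$. Let $\bu,\bv,p$ be as in Definition~\ref{defAdm}. Conditions (i) and (ii) give $u_i\equiv v_i\equiv u_0-ip$ modulo $\Z$, so $\bu$ and $\bv$ are offsets. Conditions (i) and (iii) are the hypotheses of Theorem~\ref{thmCauchy}.

Both $\fX_\br$ and $\fX_\bs$ equal $\fX_\bg$. On the diagonal we have $V'_j=V_{j+1}$, and therefore $\fa=\fn_\bg$ and $\fa^+=\mathfrak m$. Thus the part of $\cA_\bg$ of degree $d$ in $t$ is the restriction of $\cK^d_{\br,\bs}$ to the diagonal. By Theorem~\ref{thmCauchy}, it is an iterated extension of objects
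\[
\cE^{\bu'}_\alpha\otimes(\cF^{\bv'}_\beta)^\vee,\qquad\bu'=(u_1,\ldots,u_h),\quad\bv'=(v_0,\ldots,v_{h-1}).
\]
Condition (ii) says that $\bu'-\kappa+(p,\ldots,p)=\bv'$. By \eqref{eqWind},
\[
H^i\bigl(P_\bg,\cE^{\bu'}_\alpha\otimes(\cF^{\bv'}_\beta)^\vee\otimes{\det}^\kappa\otimes W\bigr)
=\Ext^i\bigl(\cF^{\bv'}_\beta,\cE^{\bv'}_{\alpha+\kappa}\otimes W\bigr).
\]
This is zero for $i\neq0$ by Corollary~\ref{corLLT}, which proves the vanishing.

Let $W^*$ be irreducible with character $\chi_\gamma$. The complex \eqref{eqCE} for $\cA_\bg\otimes{\det}^\kappa\otimes W$ is finite-dimensional, because the weights of $\fn_\bg^*$ are positive roots. It consists of polynomial $\GL_2$-modules. By Bott's theorem and \eqref{eqH}, its Euler characteristic is the coefficient of $\chi_\gamma$ in $H_{\bg,\kappa}$. That coefficient is therefore the character of the $\GL_2$-module $H^0$.
\end{proof}

\subsection{Schur Catalanimals}
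Fix a nonempty partition $\lambda$ and coprime $m,n\geq1$. For $1\leq x\leq\lambda_1$ put
\[
a_x=m(x-1-\lambda'_x),\qquad b_x=m(x-1),
\]
and let $I=\{a_x\}$ and $J=\{b_x\}$. The $x$th column of the $m$-stretch of $\lambda$ has one box of each content in the interval $(a_x,b_x]$. For $a_1<c\leq b_{\lambda_1}$, set
\[
g_c=\#\{x:a_x<c\leq b_x\},\qquad
\kappa_c=\one_{c\in I}-\one_{c-1\in J}+\Bigl\lceil\frac{cn}m\Bigr\rceil-\Bigl\lceil\frac{(c-1)n}m\Bigr\rceil.
\]
The blocks are listed by increasing $c$. Each $g_c$ is positive, since $a_{x+1}\leq b_x$.

\begin{theorem}[{\cite[Theorem~8.3.1]{LLTcat}, \cite[Proposition~2.3.2]{dens}}]\label{thmSchurCat}
With this notation,
\[
s_\lambda[-MX^{m,n}]\cdot1=(-qt)^{\iota(\lambda)}(qt)^{\sum_c\binom{g_c}2}\,\omega\,(H_{\bg,\kappa})_{\pol}.
\]
\end{theorem}

This is the formula for LLT Catalanimals in the case of one component, written in terms of columns. To compare it with the form in~\cite[Sections~5.1 and~6.2]{GKQZ}, note that the diagonal of content $c$ contains no first box of a row exactly when $c-1\in J$. It contains no last box of a row exactly when $c\in I$.

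\begin{lemma}\label{lemSchurAdm}
The pair $(\bg,\kappa)$ is admissible.
\end{lemma}

\begin{proof}
For $a_1\leq c\leq b_{\lambda_1}$, put
\[
u_c=\one_{c\in I}+\lceil cn/m\rceil-pc,\qquad v_c=\one_{c\in J}+\lceil cn/m\rceil-pc.
\]
Condition (i) is the identity $g_{c+1}-g_c=\one_{c\in I}-\one_{c\in J}$, and (ii) is immediate.

First take $p=n/m$. All elements of $I$ and $J$ are multiples of $m$. So $u_c$ and $v_c$ lie in $\{0,1\}$ if $m$ divides $c$, and in $(0,1)$ otherwise. In particular $u_c\geq u_{c'}-1$ for all $c,c'$. If $v_c=1$, then $c\in J$, and every larger multiple of $m$ in our range also lies in $J$. Hence $v_{c'}>v_c-1$ whenever $c<c'$.

Now increase $p$ slightly to an irrational number. For $c<c'$ this increases $u_c-u_{c'}$, so the inequalities for $\bu$ become strict. Those for $\bv$ remain strict. This gives (iii).
\end{proof}

\begin{corollary}[$=$ Theorem~\ref{thmNabla}]
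Each Schur coefficient of $(-1)^{\iota(\lambda)}\nabla^ms_\lambda$ is $\GL_2$-positive.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thmSchurCat} with $n=1$, Lemma~\ref{lemSchurAdm}, and Theorem~\ref{thmVanish}. Multiplication by $qt$ preserves $\GL_2$-positivity.
\end{proof}

\subsection{Example}
Let $\lambda=(2,2)$ and $m=n=1$. Then $I=\{-2,-1\}$ and $J=\{0,1\}$, so $\bg=(1,2,1)$ and $\kappa=(2,1,0)$. The polynomial part of $H_{\bg,\kappa}$ is $s_{211}+(q+t)s_{31}+qt\,s_4$, and Theorem~\ref{thmSchurCat} gives
\[
\nabla s_{22}=-q^2t^2\bigl(s_{31}+(q+t)s_{211}+qt\,s_{1111}\bigr).
\]
The cancellation controlled by Theorem~\ref{thmVanish} is visible further along the series. Write $[a]=s_{(a-1)}(q,t)$. Expanding \eqref{eqH}, we find that the coefficient of $\chi_{(5,1,-1,-1)}$ is
\[
[3]\bigl([2]-qt\bigr)+\bigl([4]+qt[2]\bigr)[2]-[4]
=s_{21}(q,t)+s_4(q,t)+s_{31}(q,t)+s_{22}(q,t).
\]
The term $-qt[3]$ comes from the Koszul complex, and the term $-[4]$ comes from first cohomology on the partial flag variety. Both cancel, and an $11$-dimensional $\GL_2$-module remains.

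\section{Other slopes and paths under a line}\label{secGen}
In this section we finish the proof of Theorem~\ref{thmGen} and record a consequence for parking functions.

Let $c>0$, let $p>0$ be irrational, and let $N\geq\lfloor c\rfloor$ be an integer. Put $l=\lfloor c/p\rfloor+1$ and
\[
y_0=N,\qquad y_i=\lfloor c-pi\rfloor\quad(0<i<l),\qquad y_l=0.
\]
The triangular partition below the line $y=c-px$ is $\tau=(y_1,\ldots,y_{l-1})$, and every triangular partition arises in this way. With $\kappa_i=y_{i-1}-y_i$, define
\[
A_{\tau,N}=\omega\,(H_{(1^l),\kappa})_{\pol}.
\]
By~\cite[Corollary~3.7.2]{line}, this is the function $D_\kappa\cdot1$. By~\cite[Theorem~5.5.1]{line} and the remark following it, it is the generating function of labeled paths below the line that start at height $N$.

\begin{proof}[Proof of Theorem~\ref{thmGen}]
Conjecture~\ref{conjB} follows from Theorem~\ref{thmSchurCat}, Lemma~\ref{lemSchurAdm}, and Theorem~\ref{thmVanish}.

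For Conjecture~\ref{conjBM}, we show that $((1^l),\kappa)$ is admissible. Put $w_i=c-pi-y_i$. Take $u_i=w_i$ for $1\leq i\leq l$ and $v_i=w_i$ for $0\leq i<l$, and set $u_0=w_0+1$ and $v_l=w_l+1$. Conditions (i) and (ii) hold by construction. We have $w_i<1$ for all $i$, and $w_i\geq0$ for $0<i<l$. This gives (iii), and Theorem~\ref{thmVanish} applies.
\end{proof}

By the rational shuffle theorem of Mellit~\cite{Mel}, the coefficient of $x_1\cdots x_{kn}$ in $e_k[-MX^{m,n}]\cdot1$ enumerates the $(km,kn)$-parking functions by area and dinv. This coefficient is a nonnegative integer combination of Schur coefficients. The case $\lambda=(1^k)$ of Theorem~\ref{thmGen} thus gives the following inequality in every rectangle, whether or not its sides are coprime.

\begin{corollary}
Let $f(a,b)$ be the number of $(km,kn)$-parking functions with area $a$ and dinv $b$. Then $f(a,b)\leq f(a+1,b-1)$ whenever $a<b$.
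\end{corollary}

\end{document}
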